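# The fully nonlinear obstacle problem without a sign condition

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $F$ be convex and uniformly elliptic. We prove that every entire solution of $F(D^2u)=\chi_{\{\nabla u\ne0\}}$ with quadratic growth is either convex or a quadratic polynomial. This settles the classification problem left open by Lee–Shahgholian and Figalli–Shahgholian. We deduce Caffarelli's dichotomy with no sign or thickness assumption. For $F\in C^1$ we also prove uniqueness of blow-ups at singular points and the $C^1$ stratification of the singular set. Finally, we classify solutions in a half-space and show that the free boundary of the no-sign obstacle problem is a uniformly $C^1$ graph near contact points with the fixed boundary. All results hold in every dimension.

## 1. Introduction

Let $n\ge2$, and let $F$ satisfy $F(0)=0$ and
$$\mathcal P^-(M-N)\le F(M)-F(N)\le\mathcal P^+(M-N),$$
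where $\mathcal P^\pm$ are the Pucci operators with constants $0<\lambda_0\le\lambda_1$. Fix $K\geq1$. A *solution* in an open set $D$ is a function $u\in C^{1,1}_{\rm loc}(D)$ such that
$$F(D^2u)=\chi_{\{\nabla u\neq0\}},\qquad |D^2u|\le K\qquad\text{a.e. in }D.\tag{1}$$
It is *global* if $D=\mathbb R^n$.

Equation (1) is the superconductivity problem. Since $\nabla u=0$ a.e. on $\{u=0\}$ and $D^2u=0$ a.e. on $\{\nabla u=0\}$, it contains the no-sign obstacle problem $F(D^2u)=\chi_{\{u\ne0\}}$.

For convex or concave $F$, the Hessian bound is no restriction. Indeed, $W^{2,n}$ solutions are locally $C^{1,1}$, both in the interior [FS] and up to a flat boundary on which they vanish [IM1]. By scaling, entire solutions with quadratic growth have bounded Hessian.

With closures and boundaries taken relative to $D$, put
$$Z=\{\nabla u=0\},\qquad \Lambda=\overline{\operatorname{int}Z},\qquad\Omega=D\setminus\Lambda .$$
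The free boundary is $\partial Z$. We use the following notation.

- $u_{x,r}(y)=r^{-2}(u(x+ry)-u(x))$. Limits along sequences $r\to0$ are *blow-ups*.
- $p_A(x)=\frac12x\cdot Ax$, and $\mathcal Q$ is the set of quadratic polynomials $q$ with $F(D^2q)=1$.
- The *half-space solutions* are $h_\nu=\frac{\gamma(\nu)}2(x\cdot\nu)_+^2$, where $|\nu|=1$ and $F(\gamma(\nu)\,\nu\otimes\nu)=1$.
- A point of $\partial Z$ is *regular* if some blow-up there is a half-space solution. The remaining points form the *singular set* $\Sigma$.
- $\operatorname{MD}(S)$ is the least width of a slab containing $S$.

Constants and moduli of continuity are *universal* if they depend only on $n,F,K$. The letter $\omega$ always denotes a universal modulus.

### Previous results

For the Laplacian, the theory without a sign condition is due to Caffarelli–Karp–Shahgholian [CKS] and Caffarelli–Salazar–Shahgholian [CSS] in the interior, and to Shahgholian–Uraltseva [SU] at the fixed boundary; see also [KM, PSU]. It relies on monotonicity formulas that are unavailable for nonlinear $F$. Uniqueness of singular blow-ups for the Laplacian was proved by Chen–Feng–Li [CFL] for the no-sign problem, and by Chen–Feng–Li–Wang [CFLW] for (1).

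For convex $F$ and **nonnegative** solutions of the obstacle problem, Caffarelli's theory [C1, C2] was extended by Lee [L] at regular points. Savin–Yu [SY] extended it at singular points, under a differentiability assumption on $F$. Cao–Li [CL] describe the nonnegative global solutions.

For nonlinear $F$ without a sign condition, the work of Lee–Shahgholian [LS] left two problems open: $C^{1,1}$ regularity and the classification of global solutions. Figalli–Shahgholian [FS] solved the first. They obtained free boundary regularity assuming thickness of $Z$ at *all nearby free boundary points and all scales*; see also [IM2]. They note that "a complete regularity of the free boundary still remains open due to lack of new technique to classify global solutions."

At the fixed boundary, Indrei–Minne [IM1] proved tangential touch in the plane. Indrei [I1, I2] proved it in all dimensions for convex $C^1$ operators. In [I1], $C^1$ regularity near contact points is obtained when $u\ge0$ or under the thickness assumption.

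### New results

**Theorem 1.** *Let $F$ be convex and let $u$ be a global solution. If $\Lambda=\emptyset$, then $u\in\mathcal Q$. If $\Lambda\neq\emptyset$, then $u$ is convex.*

In the second case $u-\min u$ is a nonnegative solution of the obstacle problem. Thus dropping the sign condition creates no new global solutions other than polynomials.

**Theorem 2.** *Let $F$ be convex, let $u$ be a solution in $B_1$, and let $0\in\partial Z$.*

*(a) If $0$ is regular, then near $0$ the set $\partial Z$ is a $C^1$ hypersurface of regular points, and $u-u(0)$ is a nonnegative solution of the obstacle problem. Otherwise, every blow-up at $0$ is a polynomial $p_A\in\mathcal Q$.*

*(b) For each $\tau>0$ there are $r_\tau,c_\tau>0$, depending only on $\tau,n,F,K$, with the following property. If $\operatorname{MD}(Z\cap B_r)\ge\tau r$ for a single $r\le r_\tau$, then $0$ is regular and $\partial Z\cap B_{c_\tau r}$ is a $C^1$ graph.*

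*(c) If $0\in\Lambda$, then $D^2u\ge-\omega(r)I$ a.e. in $B_r$, for all $r<1$.*

**Theorem 3.** *Let $F$ be convex and $C^1$, and let $u$ be a solution in $B_1$. For each $z\in\Sigma\cap B_{1/2}$ there is a matrix $A_z$ with $F(A_z)=1$ such that*
$$|u(x)-u(z)-p_{A_z}(x-z)|\le\omega(|x-z|)\,|x-z|^2 .$$
*The map $z\mapsto A_z$ is continuous. Near $z$, the set $\Sigma$ lies in a $C^1$ manifold of dimension $\dim\ker A_z$.*

**Theorem 4.** *Let $F$ be any uniformly elliptic operator as above.*

*(a) A solution in $\mathbb R^n_+$ that vanishes on $\{x_n=0\}$ is a quadratic polynomial or depends only on $x_n$.*

*Now let $u$ be a solution in $B_1^+$ that vanishes on $\{x_n=0\}$, and suppose that $0$ is a limit of points of $\partial Z\cap B_1^+$.*

*(b) $Z\subset\{x_n\le\omega(|x|)|x|\}$.*

*(c) In a cylinder $\{|x'|<r_0,\ 0<x_n<r_0\}$ of universal size,*
$$\{u=|\nabla u|=0\}=\{0<x_n\le g(x')\},$$
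*where $g\ge0$ is $C^1$, $g(0)=|\nabla g(0)|=0$, and $\nabla g$ has a universal modulus of continuity.*

*(d) If $F$ is convex or concave, then $|u(x)-\frac12\gamma(e_n)x_n^2|\le\omega(|x|)|x|^2$.*

Part (b) extends the known tangential touch theorems to arbitrary $F$. Part (c) removes the sign and thickness assumptions of [I1]. The moduli in these theorems come from compactness and are not explicit. We do not treat the interior problem for nonconvex $F$.

### Idea of the proof of Theorem 1

The classical argument rescales a nonconvex solution where its least Hessian eigenvalue approaches the infimum $-m$. Without a sign or thickness assumption, the limit can be an indefinite polynomial, and there is no contradiction.

We rescale a second time, around a carefully selected ball of $Z$. Porosity makes the change of the Hessian between the two scales summable. This gives a solution that is constant on a unit ball but has the same indefinite polynomial at infinity. That polynomial has rank at least two, so $Z$ lies near a subspace of codimension two. A barrier iteration then shows that the solution differs from a quadratic polynomial by $o(|x|)$, which contradicts the extremality of $m$.

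## 2. Preliminaries

We use the standard theory in [CC]: the maximum principles and Hopf's lemma, the ABP and weak Harnack inequalities, the local maximum principle, and stability of viscosity solutions. For $C^{1,1}$ functions, a.e. and viscosity inequalities are equivalent.

We also use the Evans–Krylov estimate. If $G$ is convex or concave and uniformly elliptic, $G(0)=0$, and $G(D^2v)=0$ in $B_1$, then
$$\|v\|_{C^{2,\alpha}(B_{1/2})}\le C\|v\|_{L^\infty(B_1)},$$
where $C,\alpha$ depend only on $n$ and the ellipticity constants. The same estimate holds in half-balls if $v=0$ on the flat boundary [S].

In this section $F$ need not be convex. Lemma 2.1 is essentially [FS, Lemma 3.1]. Put $c_0=1/(4n\lambda_1)$.

**Lemma 2.1.** *Let $u$ be a solution in a bounded open set $V$, continuous on $\overline V$. If $z\in V\setminus\operatorname{int}Z$, then*
$$\max_{\partial V}\,(u-c_0|x-z|^2)\ge u(z).$$
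*In particular, $\max_{\overline B_r(z)}|\nabla u|\ge c_0r$ whenever $\overline B_r(z)\subset V$.*

*Proof.* By approximation, assume $\nabla u(z)\ne0$. At an interior maximum point $y$ of $u-c_0|x-z|^2$ we have $\nabla u(y)=2c_0(y-z)$. Hence $y\ne z$ and $\nabla u(y)\neq0$. The equation then gives $1\le F(2c_0I)\le\frac12$, which is absurd. ∎

By Arzelà–Ascoli, solutions $u_k$ with $u_k,\nabla u_k$ bounded at a point subconverge in $C^1_{\rm loc}$. By stability in $\{\nabla u\ne0\}$, the limit $u$ is a solution. Lemma 2.1 gives:
$$\text{each compact subset of }\operatorname{int}Z(u)\text{ lies in }\operatorname{int}Z(u_k)\text{ for large }k.\tag{2}$$
In particular, limits of free boundary points are free boundary points.

Define $\rho_u(x)=\operatorname{dist}(x,\{\nabla u\ne0\})$.

**Lemma 2.2.** *We have $|\partial Z|=0$. There is a universal $\alpha_0\in(0,1)$ such that, if $\rho_u\le\delta$ on $B_{2r}(z)\subset D$, then*
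$$|Z\cap B_r(z)|\le C(\delta/r)^{\alpha_0}r^n .$$

*Proof.* Let $Q\subset D$ be a cube of side $s$. Suppose that $\nabla u\neq0$ at some point within distance $s/4$ of its centre. By Lemma 2.1, $|\nabla u|\ge c_0s/8$ at a point within distance $3s/8$ of the centre. Since $\nabla u$ is Lipschitz, there is a universal integer $L$ such that one of the $L^n$ congruent subcubes of $Q$ misses $Z$.

This applies to every cube in $B_{2r}(z)$ of side at least $8\delta$. Cover $B_r(z)$ by boundedly many cubes in $B_{2r}(z)$ of side comparable to $r$, and subdivide repeatedly. Each generation removes a fraction $L^{-n}$ of the remaining volume. This proves the estimate.

If there is no such point in $Q$, then its central ball lies in $\operatorname{int}Z$. So for $L$ large, every cube has a subcube missing $\partial Z$. Hence $|\partial Z|=0$. ∎

Consequently $F(D^2u)=\chi_\Omega$ a.e. If $F$ is convex or concave, then $u\in C^{2,\alpha}_{\rm loc}(\Omega)$.

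**Lemma 2.3.** *For every $e\in\mathbb R^n$, the following hold in $\Omega$ in the viscosity sense:*

*(i) $\mathcal P^-(D^2\partial_eu)\le0\le\mathcal P^+(D^2\partial_eu)$;*

*(ii) $\mathcal P^+\big(D^2(|\nabla u|^2-\partial_eu)\big)\ge c_1:=\lambda_0/(n\lambda_1^2)$;*

*(iii) if $F$ is convex, $\mathcal P^-(D^2\partial_{ee}u)\le0$.*

*Proof.* First difference quotients satisfy (i), and for convex $F$ symmetric second difference quotients satisfy (iii). Both converge locally uniformly.

For (ii), work in a ball compactly contained in $\Omega$. For small $t>0$ let
$$u^t(x)=\max_y\Big(u(y)-\frac{|x-y|^2}{4t}\Big).$$
The maximizer is determined by the bi-Lipschitz relation $x=y-2t\nabla u(y)$, and $\nabla u^t(x)=\nabla u(y)$. With $H=D^2u(y)$ we get, for a.e. $x$,
$$D^2u^t(x)=H(I-2tH)^{-1}\ge H+tH^2 .$$
Since $F(H)=1$, we have $\operatorname{tr}H^2\ge1/(n\lambda_1^2)$. Hence $F(D^2u^t)\ge1+c_1t$. Therefore $w_t=(u^t-u(\cdot+te))/t$ satisfies $\mathcal P^+(D^2w_t)\ge c_1$. Finally, $w_t\to|\nabla u|^2-\partial_eu$ locally uniformly. ∎

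## 3. Global solutions

### 3.1. Quadratic approximation

In this subsection $F$ is convex or concave. Let $D_r$ be the ball of radius $r$ about a fixed point. For use in Section 6, we also allow half-balls centred on $\{x_n=0\}$. In that case $u$ and the polynomials in $\mathcal Q$ are required to vanish on $\{x_n=0\}$.

Let $v_r$ solve $F(D^2v_r)=1$ in $D_r$ with $v_r=u$ on $\partial D_r$. Define
$$d(r)=r^{-2}\|u-v_r\|_{L^\infty(D_r)},\qquad \varepsilon(r)=r^{-2}\min_{q\in\mathcal Q}\|u-q\|_{L^\infty(D_r)},$$
and let $A(r)$ be the Hessian of a minimizer. The Hessian bound and the ABP estimate give
$$\varepsilon(r)\le C,\qquad d(r)\le C\big(r^{-n}|Z\cap D_r|\big)^{1/n}.\tag{3}$$

The next lemma is a form of Caffarelli's perturbation argument [CC, Chapter 8].

**Lemma 3.1.** *There is a universal $\kappa\in(0,\alpha_0/n]$ with the following properties. The constants $C$ may also depend on $C_0$ and $\sigma$.*

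*(a) If $d(r)\le C_0((\delta/r)^\kappa+r^\kappa)$ for $\delta\le r\le1$, then*
$$\varepsilon(r)+|A(r)-A(s)|\le C\big((\delta/r)^\kappa+s^\kappa\big)\qquad(\delta\le r\le s\le1).$$

*(b) If $\sigma>0$ and $d(R)\le C_0R^{-\sigma}$ for all $R\ge1$, then $A(R)$ has a limit $A_\infty$, and*
$$\varepsilon(R)+|A(R)-A_\infty|\le CR^{-\sigma}\qquad(R\ge1).$$

*Proof.* Let $q$ be a minimizer at scale $r$. The function $v_r-q$ solves the equation with operator $F(D^2q+\cdot)-1$. By the maximum principle it is bounded by $r^2\varepsilon(r)$. The second-order Taylor polynomial of $v_r$ at the centre belongs to $\mathcal Q$. By Evans–Krylov, it approximates $v_r$ in $D_{\theta r}$ within $C\theta^{2+\alpha}r^2\varepsilon(r)$. Thus, for a small universal $\theta$,
$$\varepsilon(\theta r)\le\tfrac12\varepsilon(r)+\theta^{-2}d(r).\tag{4}$$
Equivalence of norms on quadratic polynomials gives
$$\varepsilon(s)+|A(s)-A(r)|\le C\varepsilon(r)\qquad(\theta r\le s\le r).\tag{5}$$

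Choose $\kappa\le\alpha_0/n$ with $\theta^\kappa>\frac12$. In case (a), iterating (4) from scale $1$ gives $\varepsilon(r)\le C((\delta/r)^\kappa+r^\kappa)$. In case (b), iterate (4) from scale $\theta^{-j}R$ and let $j\to\infty$. Since $\varepsilon$ is bounded, this gives $\varepsilon(R)\le CR^{-\sigma}$. In both cases, summing (5) over geometric scales completes the proof. ∎

### 3.2. Selection of a scale

**Proposition 3.2.** *Let $F$ be convex. Let $u_k$ be solutions in $B_8$ that converge uniformly to $p\in\mathcal Q$, and put $A=D^2p$. Suppose that $\Lambda(u_k)\cap\overline B_1\ne\emptyset$ for all $k$. Then there is a global solution $U$, with the same constant $K$, such that*
$$B_1\subset Z(U),\qquad\rho_U\le1\ \text{ in }\mathbb R^n,\qquad U_{0,R}\to p_A\ \text{ as }R\to\infty .$$

*Proof.* Write $\rho_k=\rho_{u_k}$. The set $\{\nabla p\ne0\}$ is dense and the convergence holds in $C^1_{\rm loc}$. Hence $\rho_k\to0$ uniformly on $\overline B_7$.

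Choose $z_k\in B_2$ with $\rho_k(z_k)>0$. Let $y_k$ maximize
$$\sqrt{\rho_k(x)}-|x-z_k|$$
over $\overline B_7$, and put $\delta_k=\rho_k(y_k)$. Then $0<\delta_k\to0$ and $|y_k-z_k|\le\sqrt{\delta_k}$. For large $k$, maximality gives
$$\sqrt{\rho_k(x)}\le\sqrt{\delta_k}+|x-y_k|\qquad\text{in }B_4(y_k).\tag{6}$$

Consider the quantities of §3.1 for $u_k$, centred at $y_k$. By (6), $\rho_k\le2\delta_k+8r^2$ on $B_{2r}(y_k)$ for $r\le1$. Lemma 2.2 and (3) yield
$$d_k(r)\le C\big((\delta_k/r)^\kappa+r^\kappa\big)\qquad(\delta_k\le r\le1).$$
For each fixed $s$ we have $A_k(s)\to A$. Apply Lemma 3.1(a) with $r=R\delta_k$, let $k\to\infty$, and then let $s\to0$. This gives
$$\limsup_k\big(\varepsilon_k(R\delta_k)+|A_k(R\delta_k)-A|\big)\le CR^{-\kappa}\qquad(R\ge1).\tag{7}$$

Let $U$ be a subsequential limit of $U_k=(u_k)_{y_k,\delta_k}$. Then $B_1\subset Z(U)$. By (6), $\rho_{U_k}(x)\le(1+\sqrt{\delta_k}\,|x|)^2$, so (2) gives $\rho_U\le1$.

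By (7), $U-p_A$ is within $CR^{2-\kappa}$ of an affine function on $B_R$. Hence every limit of $U_{0,R}$ as $R\to\infty$ equals $p_A$ plus an affine function. Such a limit vanishes to first order at $0$, so it equals $p_A$. ∎

### 3.3. Sublinear asymptotics

**Proposition 3.3.** *Let $F$ be convex. Let $U$ be a global solution with $\rho_U\le1$ and $U_{0,R}\to p_A$ as $R\to\infty$. If $\operatorname{rank}A\ge2$, then there is $b\in\mathbb R^n$ such that*
$$U(x)=p_A(x)+b\cdot x+o(|x|)\qquad\text{as }|x|\to\infty .$$

*Proof.* In this proof, constants may depend on $A$ and on the exponent $\sigma$. Write $d(x,R)$ for the quantity $d(R)$ centred at $x$, and consider the statement
$$H(\sigma):\qquad d(x,R)\le CR^{-\sigma}\quad\text{for all }x\in\mathbb R^n,\ R\ge1 .$$
By Lemma 2.2 and (3), $H(\alpha_0/n)$ holds.

Put $\varphi=U-p_A$ and assume $H(\sigma)$. Lemma 3.1(b) applies at every centre, and the limit matrix is always $A$. So for all $x$ and all $R\ge1$ there is an affine function $\ell_{x,R}$ with
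$$\|\varphi-\ell_{x,R}\|_{L^\infty(B_R(x))}\le CR^{2-\sigma}.\tag{8}$$
It follows that
$$|\nabla\ell_{x,R}-\nabla\ell_{y,2R}|\le CR^{1-\sigma}\qquad\text{if }|x-y|\le R.\tag{9}$$

Set $\beta=1-\lambda_0/(2\lambda_1)\in[\frac12,1)$.

**Claim.** *If $0<\sigma<1$, then $H(\sigma)$ implies $H((2-\beta)\sigma)$.*

Since $D^2\varphi$ is bounded, (8) gives $|\nabla\varphi(x)-\nabla\ell_{x,R}|\le C$ for $1\le R\le2$. Summing (9) over dyadic scales gives $|\nabla\varphi(x)-\nabla\ell_{x,R}|\le CR^{1-\sigma}$ for all $R\ge1$. Using (9) once more,
$$|\nabla\varphi(x)-\nabla\varphi(y)|\le CR^{1-\sigma}\qquad\text{if }|x-y|\le R,\ R\ge1.$$
On $Z$ we have $\nabla\varphi(x)=-Ax$. Therefore $|A(x-y)|\le CR^{1-\sigma}$ for $x,y\in Z\cap B_R(z)$.

Fix a ball $B_R(z)$ with $R\geq1$. If it misses $Z$, then $d(z,R)=0$. Otherwise choose $y\in Z\cap B_R(z)$. Let $\pi$ be the orthogonal projection onto the span of two orthogonal eigenvectors of $A$ with nonzero eigenvalues. With $t=|\pi(x-y)|$, we have
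$$Z\cap B_R(z)\subset\{t\le\delta\},\qquad\delta=CR^{1-\sigma}.$$

Consider the barrier
$$\psi=\delta^{2-\beta}(\delta^2+t^2)^{\beta/2}.$$
The eigenvalues of $D^2\psi$ are $\psi'/t$, $\psi''$ and $n-2$ zeros, where
$$\frac{\psi'}t=\beta\Big(\frac{\delta^2}{\delta^2+t^2}\Big)^{1-\beta/2},\qquad\psi''\ge-(1-\beta)\frac{\psi'}t .$$
Hence
$$\mathcal P^-(D^2\psi)\ge\frac{\lambda_0}2\,\frac{\psi'}t\ge\frac{\lambda_0}8\chi_{\{t\le\delta\}}.$$

Let $v_R$ be the replacement of $U$ in $B_R(z)$ from §3.1. Then $w=U-v_R$ is nonnegative, vanishes on $\partial B_R(z)$, and satisfies $\mathcal P^+(D^2w)\ge-\chi_{\{t\le\delta\}}$ a.e. So $w+8\psi/\lambda_0$ is a subsolution of $\mathcal P^+$. The maximum principle gives
$$0\le w\le\frac8{\lambda_0}\max_{\overline B_R(z)}\psi\le C\delta^{2-\beta}R^\beta=CR^{2-(2-\beta)\sigma}.$$
This proves the claim.

Note that $2-\beta>1$, and that $H(\sigma)$ implies $H(\sigma')$ for $\sigma'<\sigma$. So finitely many applications of the claim give $H(\sigma)$ for some $\sigma\in(1,2)$. By (9), $\nabla\ell_{0,2^j}$ then converges to a vector $b$ with error $O(2^{j(1-\sigma)})$. By (8), the oscillation of $\varphi-b\cdot x$ on $B_R$ is $O(R^{2-\sigma})=o(R)$. ∎

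### 3.4. Proof of Theorem 1

If $\Lambda=\emptyset$, then $F(D^2u)=1$ in $\mathbb R^n$. The rescaled Evans–Krylov estimate shows that $D^2u$ is constant.

Let $\mathcal G$ be the class of all global solutions, with the given $F$ and $K$, for which $\Lambda\ne\emptyset$. Let $m\in[0,K]$ be the least number such that $D^2u\ge-mI$ a.e. for every $u\in\mathcal G$. Suppose that $m>0$.

*Step 1: an extremal polynomial.* This step follows [FS, Proposition 3.2]. Choose $u_k\in\mathcal G$ and $x_k\in\Omega(u_k)$ such that the least eigenvalue of $D^2u_k(x_k)$ tends to $-m$. After translating, rescaling and subtracting a constant,
$$x_k=0,\qquad u_k(0)=0,\qquad\operatorname{dist}(0,\Lambda(u_k))=1.$$
A subsequence converges to a global solution $u$, and the convergence is in $C^2_{\rm loc}(B_1)$. Thus $B_1\subset\Omega(u)$, $D^2u\ge-mI$, and $\partial_{ee}u(0)=-m$ for some unit vector $e$.

Let $O$ be the component of $\Omega(u)$ containing $B_1$. By Lemma 2.3(iii) and the strong maximum principle, $\partial_{ee}u=-m$ in $O$. Since $D^2u+mI\ge0$, it follows that $D^2u\,e=-me$ in $O$. So $\partial_eu=c-m\,x\cdot e$ there. As $\nabla u=0$ on $\partial O$, the set $\partial O$ lies in the hyperplane $P=\{m\,x\cdot e=c\}$.

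Each open side of $P$ is therefore contained in $O$ or disjoint from it. If only one side lies in $O$, then $\nabla u=0$ on $P$. Integrating in the direction $e$ gives $D^2u=-m\,e\otimes e$ in $O$, contradicting $F(D^2u)=1$. So both sides lie in $O$. Hence $\Lambda(u)=\emptyset$ and $u\in\mathcal Q$.

The matrix $A=D^2u$ satisfies $Ae=-me$. It also has a positive eigenvalue, because $F(A)=1$. Thus $\operatorname{rank}A\ge2$.

*Step 2: the contradiction.* Apply Proposition 3.2 to $u_k$. The resulting solution $U$ belongs to $\mathcal G$, so
$$f(t)=U(te)+\tfrac m2t^2$$
is convex on $\mathbb R$. By Proposition 3.3, $f(t)=(b\cdot e)t+o(|t|)$ as $t\to\pm\infty$. A convex function with the same slope at both ends is affine. But $U$ is constant on $B_1$, so $f''=m>0$ on $(-1,1)$. This contradiction shows that $m=0$. ∎

### 3.5. Proof of Theorem 2(c)

Suppose the statement fails. Then there are $\eta>0$, solutions $u_k$ with $0\in\Lambda(u_k)$, and points $x_k\in\Omega(u_k)$ tending to $0$, such that $D^2u_k(x_k)$ has an eigenvalue below $-\eta$.

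Rescale about $x_k$ by $\operatorname{dist}(x_k,\Lambda(u_k))$. A subsequence converges to a global solution, in $C^2$ near the origin. The limit is not convex, so by Theorem 1 it is a nonconvex polynomial in $\mathcal Q$. Proposition 3.2 then yields a nonconvex global solution with $\Lambda\ne\emptyset$, contradicting Theorem 1. ∎

## 4. Regular points

We use directional monotonicity and Caffarelli's idea of opening the cone of monotone directions; compare [C2, PSU, FS]. Until the proof of Theorem 2, $F$ need be neither convex nor differentiable.

For $|\nu|=1$ and $0<s<1$, let $\mathcal C(\nu,s)=\{e:e\cdot\nu>s|e|\}$. We call $u$ *$\mathcal C$-monotone* if $\partial_eu\ge0$ for all $e\in\mathcal C$.

**Lemma 4.1.** *Let $u$ be a solution in $B_1$.*

*(a) There is a universal $\eta_*>0$ such that, for any $e\in\mathbb R^n$, if $|\nabla u|^2-\partial_eu\le\eta_*$ in $B_1$, then $|\nabla u|^2\le\partial_eu$ in $B_{1/2}$.*

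*(b) For each $s$ there is $\eta(s)>0$ such that, if $|\nabla u-\nabla h_\nu|\le\eta(s)$ in $B_1$, then $u$ is $\mathcal C(\nu,s)$-monotone in $B_{1/2}$.*

*Proof.* (a) Put $w=|\nabla u|^2-\partial_eu$ and $c=c_1/(4n\lambda_1)$. Suppose $w(z)>0$ with $z\in B_{1/2}$. Then $w-c|x-z|^2$ has a positive maximum on $\overline B_{1/4}(z)$, attained at a point where $\nabla u\ne0$. By Lemma 2.3(ii), this point is not interior. Hence $\sup w>c/16$, and we may take $\eta_*=c/16$.

(b) Let $T=1/(\lambda_0s)$. For unit vectors $e\in\mathcal C(\nu,s)$ we have $|\nabla h_\nu|^2\le T\partial_eh_\nu$ in $B_1$. Apply (a) to the vector $Te$. ∎

**Lemma 4.2.** *Let $u$ be a $\mathcal C$-monotone solution in a convex open set $D$, where $\mathcal C=\mathcal C(\nu,s)$. Then $Z=\Lambda$. For every $x\in Z$, we have $u=u(x)$ on $(x-\mathcal C)\cap D$.*

*Proof.* Monotonicity gives $\partial_\nu u\ge c|\nabla u|$ for some $c>0$. If $\nabla u$ vanished at a point of $\Omega$, then Lemma 2.3(i) and the strong maximum principle would make it vanish nearby. This is impossible in $\Omega$, so $Z=\Lambda$.

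Let $B\subset Z$ be an open ball, with $u=a$ on $B$. Then $u\le a$ on the convex open set $(B-\mathcal C)\cap D$, which contains $B$. Since $\mathcal P^+(D^2u)\ge0$, the strong maximum principle gives $u=a$ on this set. The assertion for $x\in\Lambda$ follows by approximation. ∎

In this situation, two points of $\partial Z$ never differ by a vector of $\mathcal C$. Suppose $0\in\partial Z$ and $D=B_r$. Then in $B_{c(s)r}$ the set $Z$ is the subgraph, in the direction $\nu$, of a function with Lipschitz constant at most $s/\sqrt{1-s^2}$. There $u=u(0)$ on $Z$ and $u>u(0)$ off $Z$. If $D=\mathbb R^n$, this description is global.

**Lemma 4.3.** *If $0\in\partial Z$ and $u$ is $\mathcal C(\nu,s)$-monotone near $0$, then $0$ is regular.*

*Proof.* Let $\mathcal M$ be the set of vectors $e$ such that $\partial_eu\ge0$ in some neighbourhood of $0$. It is a convex cone with nonempty interior. Let $u_0=\lim u_{0,r_k}$ be a blow-up. Then $\partial_eu_0\ge0$ for $e\in\overline{\mathcal M}$, and $0\in\partial Z(u_0)$. In particular $\overline{\mathcal M}\neq\mathbb R^n$. By Lemma 4.2, $\{\nabla u_0\ne0\}$ is a Lipschitz epigraph, so it is connected.

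Let $e\in\partial\mathcal M$, and suppose $\partial_eu_0\not\equiv0$. By the strong maximum principle, $\partial_eu_0>0$ on $\{\nabla u_0\ne0\}$. Hence, for large $T$,
$$|\nabla u_0|^2-T\partial_eu_0\le\eta_*/2\qquad\text{on }\overline B_1 .$$
Lemma 4.1(a) then applies to $u_{0,r_k}$ and $Te'$, for one large $k$ and all $e'$ near $e$. This gives $e\in\operatorname{int}\mathcal M$, a contradiction.

So $\partial_eu_0\equiv0$ for all $e\in\partial\mathcal M$. The set $\partial\mathcal M$ disconnects $\mathbb R^n$, so its span has dimension at least $n-1$. Thus $u_0$ depends on one variable, and it is then convex by (1). It vanishes on $-\mathcal C(\nu,s)$, and $0\in\partial Z(u_0)$. Hence it is a half-space solution. ∎

**Proposition 4.4.** *Let $u$ be a solution in $B_1$ with $0\in\partial Z$ and $|\nabla u-\nabla h_\nu|\le\eta(\frac12)$. Then, in a ball of universal radius about $0$, the set $Z$ is the subgraph in the direction $\nu$ of a $C^1$ function $g$, and $\nabla g$ has a universal modulus of continuity. In that ball all free boundary points are regular, and $u\ge u(0)$ with equality exactly on $Z$.*

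*Proof.* By Lemmas 4.1–4.3, only the continuity of $\nabla g$ remains to be shown. We claim that for every $s$ there is $r(s)>0$, independent of $u$, such that for each $x\in\partial Z\cap B_{1/4}$ the function $u$ is $\mathcal C(\nu_x,s)$-monotone in $B_{r(s)}(x)$ for some $\nu_x$.

Otherwise, take counterexamples $u_k,x_k$ for the radius $1/k$, and pass to limits $u,x$. The limit $u$ is monotone in a cone in $B_{1/2}$, and $x\in\partial Z(u)$. By Lemma 4.3, some $u_{x,r}$ is within $\eta(s)/2$ of a half-space solution in $C^1(B_1)$. Lemma 4.1(b) then applies to $(u_k)_{x_k,r}$ for large $k$, a contradiction.

By the claim and Lemma 4.2, $|(y-z)\cdot\nu_x|\le s|y-z|$ for $y,z\in\partial Z\cap B_{r(s)}(x)$. For small $s$, the essential oscillation of $\nabla g$ on the corresponding neighbourhood is therefore at most $Cs$. ∎

**Proof of Theorem 2(a), (b).** We begin with (b). By Proposition 4.4, it suffices to find $r_\tau,t_\tau>0$ with the following property: under the hypothesis of (b), some $u_{0,tr}$ with $t\in[t_\tau,1]$ is within $\eta(\frac12)$ of a half-space solution in $C^1(B_1)$.

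Suppose that $r_\tau=t_\tau=1/k$ fails for a solution $u_k$ and a radius $r_k$. Let $u_0$ be a limit of $(u_k)_{0,r_k}$. Then $0\in\partial Z(u_0)$, and $Z(u_0)$ lies in no hyperplane. Hence $u_0\notin\mathcal Q$, and $u_0$ is convex by Theorem 1. So $Z(u_0)$ is convex and contains a ball $B_{2\varrho}(z)$.

Convexity gives $\nabla u_0(x)\cdot(x-y)\ge0$ for all $y\in B_{2\varrho}(z)$. Thus $\partial_eu_0\ge0$ in $B_\varrho$ for all $e\in B_\varrho(-z)$. By Lemma 4.3, some $(u_0)_{0,t}$ with $t\le1$ is within $\eta(\frac12)/2$ of a half-space solution. This contradicts the choice of $u_k$ for large $k$, and proves (b).

By (b), (2) and Theorem 1 we obtain the following fact.

> **(S)** If $0\in\Sigma(u_j)$ for solutions $u_j$ in a fixed ball, and $s_j\to0$, then every limit of $(u_j)_{0,s_j}$ has $\Lambda=\emptyset$, and so equals some $p_A\in\mathcal Q$.

Part (a) follows from (S) and Proposition 4.4. ∎

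## 5. Singular points

In this section $F$ is convex and $C^1$. We show that the drift of the Hessian across scales is produced near its kernel, and therefore has a sign. For the Laplacian, a related observation is used through exact identities in [CFLW].

Fix a smooth radial function $\zeta$ with integral $1$, positive in $B_{3/4}$ and zero elsewhere. Put $\zeta_r=r^{-n}\zeta(\cdot/r)$, and define
$$M(r)=\int D^2u\,\zeta_r,\qquad E(r)=\min_{q\in\mathcal Q}\frac1{r^2|B_r|}\int_{B_r}|u-q| .$$
Integration by parts gives
$$|M(s)-M(r)|\le C(n,\vartheta)E(r)\qquad(\vartheta r\le s\le r).\tag{10}$$

**Lemma 5.1.** *Suppose $F(A_0)=1$ and $DF(A_0)=I$. Let $\Pi$ be the orthogonal projection onto the range of $A_0$, and put $\Phi(A)=\operatorname{tr}(\Pi A)$. There are constants $\vartheta\in(0,\frac14)$ and $C_1,\eta_1>0$ such that every solution in $B_1$ with $|u-p_{A_0}|\le\eta_1$ satisfies*
$$E(\vartheta)+C_1\Phi(M(\vartheta))\le\tfrac12E(1)+C_1\Phi(M(1)).\tag{11}$$

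*Proof.* The constants $\vartheta$ and $C_1$ are chosen below and depend only on $n$. Suppose (11) fails for solutions $u_k\to p_{A_0}$. Then $\epsilon_k=E_k(1)$ is positive and tends to $0$. Let $q_k$ be a minimizer, so that $q_k\to p_{A_0}$. Put $w_k=(u_k-q_k)/\epsilon_k$, which is bounded in $L^1(B_1)$.

*The limit.* By convexity,
$$\operatorname{tr}\big(DF(D^2q_k)\,D^2w_k\big)\le\frac{F(D^2u_k)-1}{\epsilon_k}\le0 .$$
The coefficients here are constant and tend to $I$. So $w_k$ is superharmonic after a linear change of variables that tends to the identity. By compactness of $L^1$-bounded superharmonic functions, a subsequence converges in $L^1_{\rm loc}(B_1)$ to a function $w$, and $\mu=-\Delta w$ is a nonnegative measure.

On a compact subset of $B_1\setminus\ker A_0$, we have $\nabla u_k\neq0$ for large $k$. There $w_k$ solves
$$\epsilon_k^{-1}\big(F(D^2q_k+\epsilon_kD^2w_k)-1\big)=0.$$
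These operators are uniformly elliptic and converge locally uniformly to the Laplacian. The local maximum principle, the Hölder estimate and stability show that $w$ is harmonic off $\ker A_0$. Thus $\mu$ is supported in $\ker A_0$. Put $\mu_0=\mu(B_{1/2})$.

*The excess.* In $B_{1/2}$, write $w$ as the Newtonian potential of $\mu|_{B_{1/2}}$ plus a harmonic function. Their $L^1(B_{1/2})$ norms are at most $C_n\mu_0$ and $C_n(1+\mu_0)$ respectively. Let $P$ be the second-order Taylor polynomial of the harmonic part at $0$. Then
$$\frac1{\vartheta^2|B_\vartheta|}\int_{B_\vartheta}|w-P|\le C_n\vartheta+C_2\mu_0,\qquad C_2=C_2(n,\vartheta).$$
Fix $\vartheta$ with $C_n\vartheta\le\frac14$. Since $\Delta P=0$, we have $F(D^2q_k+\epsilon_kD^2P)=1+o(\epsilon_k)$. By ellipticity, $q_k+\epsilon_kP+t_k|x|^2\in\mathcal Q$ for some $t_k=o(\epsilon_k)$. Hence
$$\limsup_k E_k(\vartheta)/\epsilon_k\le\tfrac14+C_2\mu_0.\tag{12}$$

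*The drift.* Let $G\in C_c^\infty(B_1)$ be the radial solution of $-\Delta G=\zeta_\vartheta-\zeta$. Its radial derivative is
$$G'(t)=-\frac1{|\partial B_t|}\int_{B_{t/\vartheta}\setminus B_t}\zeta .$$
So $G'\le0$, and $G'(t)/t\le-c_2$ on $(0,\frac12]$ for some $c_2=c_2(n)>0$. For $y\in\ker A_0$ we have $\Pi y=0$, and therefore
$$\Phi(D^2G(y))=(\operatorname{rank}A_0)\,\frac{G'(|y|)}{|y|},$$
interpreted by continuity at $0$. Since $\operatorname{rank}A_0\ge1$,
$$\frac{\Phi(M_k(\vartheta))-\Phi(M_k(1))}{\epsilon_k}=-\int w_k\,\Delta\Phi(D^2G)\ \longrightarrow\ \int\Phi(D^2G)\,d\mu\le-c_2\mu_0.\tag{13}$$

With $C_1=C_2/c_2$, (12) and (13) give (11) for large $k$, a contradiction. ∎

**Proof of Theorem 3.** We show that the diameter of $\{M(s):0<s\le r\}$ tends to $0$ as $r\to0$, uniformly over all solutions in $B_{1/2}$ with $0\in\Sigma$.

Suppose not. Then there are such solutions $u_j$ and radii $r_j\to0$ for which the closures of $\{M_j(s):0<s\le r_j\}$ converge, in Hausdorff distance, to a compact set $\mathcal K$ of positive diameter. By (S), $F=1$ on $\mathcal K$, and for every $R$,
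$$\sup_{s\le r_j}\Big(E_j(s)+\|(u_j)_{0,s}-p_{M_j(s)}\|_{L^\infty(B_R)}\Big)\to0.\tag{14}$$

Choose $A_0\in\mathcal K$ of **maximal rank**. Make the change of variables $x=Ty$ with $T=DF(A_0)^{1/2}$. This preserves the form of (1), with new constants, and it preserves singular points. By (14), it replaces $\mathcal K$ by $T\mathcal KT$. So we may assume $DF(A_0)=I$.

Let $A\in\mathcal K$ be close to $A_0$. Since $F(A)=F(A_0)$, we have $\operatorname{tr}(A-A_0)=o(|A-A_0|)$. Write $A$ in blocks according to the splitting $\operatorname{range}A_0\oplus\ker A_0$. The block $A_{11}$ is invertible, and maximality of the rank forces
$$A_{22}=A_{21}A_{11}^{-1}A_{12}=O(|A-A_0|^2).$$
Since $\Phi(A)=\operatorname{tr}A-\operatorname{tr}A_{22}$, we conclude that
$$\sup\big\{|\Phi(A)-\Phi(A_0)|:A\in\mathcal K,\ |A-A_0|\le\eta\big\}=o(\eta)\qquad\text{as }\eta\to0.\tag{15}$$

Fix a small $\eta>0$. The path $M_j$ is continuous. So for large $j$ there is an interval $[a_j,b_j]\subset(0,r_j]$ on which $|M_j-A_0|\le\eta$, such that $|M_j-A_0|$ equals $\eta$ at one endpoint and tends to $0$ at the other. By (14), Lemma 5.1 applies to $(u_j)_{0,s}$ for all $s\in[a_j,b_j]$.

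Put $s_i=\vartheta^ib_j$, and let $N$ be the last index with $s_N\ge a_j$. Summing (11) gives
$$\sum_{i=0}^NE_j(s_i)\le2E_j(s_0)+2C_1\big(\Phi(M_j(s_0))-\Phi(M_j(s_N))\big).$$
By (10), $|M_j(a_j)-M_j(b_j)|$ is at most a constant times the left side. Let $j\to\infty$ and use (14) and (15). We obtain $\eta\le o(\eta)$, which is false for small $\eta$.

Thus, at each $z\in\Sigma\cap B_{1/2}$, the matrices $M(r)$ converge at a universal rate to a matrix $A_z$. Together with (S), this gives the expansion in the theorem.

By the expansion, the Taylor polynomials at two singular points $y,z$ differ on $B_{|y-z|}(z)$ by at most $C\omega(2|y-z|)|y-z|^2$. This gives the continuity of $A_z$ and Whitney's compatibility conditions of order two. The set $\Sigma$ is relatively closed by Theorem 2(a). As in [C2], Whitney's extension theorem locally provides $f\in C^2$ with $\nabla f(z)=0$ and $D^2f(z)=A_z$ on $\Sigma$. At $z$, some $\operatorname{rank}A_z$ components of $\nabla f$ have independent gradients. Near $z$, their common zero set is the required manifold. ∎

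## 6. The fixed boundary

In this section $F$ is only assumed to be uniformly elliptic, except in the proof of (d).

**Lemma 6.1.** *Let $w\ge0$ be Lipschitz in $\overline{\mathbb R^n_+}$, with $w=0$ on $\{x_n=0\}$ and $\mathcal P^+(D^2w)\ge0$. Put $L=\sup w/x_n$. Then $w(Rx)/R\to Lx_n$ locally uniformly as $R\to\infty$.*

*Proof.* The function $f=Lx_n-w$ is a nonnegative Lipschitz supersolution of $\mathcal P^-$. If the conclusion fails, there are $R_j\to\infty$ such that $f(R_jx)/R_j\ge c>0$ on a fixed ball compactly contained in $\mathbb R^n_+$. The weak Harnack inequality and Hopf's barrier give $f(R_jx)/R_j\ge c'x_n$ in $B_1^+$, with $c'>0$ independent of $j$. Hence $w\le(L-c')x_n$ everywhere, contradicting the definition of $L$. ∎

**Proof of Theorem 4(a).** The use of $\partial_eu/x_n$ and of a sliding ball comes from [IM1].

Let $e\perp e_n$ and $v=\partial_eu$. By Lemma 2.3(i), both $v^+$ and $v^-$ satisfy the hypotheses of Lemma 6.1. Their product vanishes, so one of the two constants $L$ is zero. Thus every tangential derivative has a fixed sign.

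If all tangential derivatives vanish, we are done. Otherwise choose $e\perp e_n$ with $\partial_eu\ge0$ and $\partial_eu(Rx)/R\to Lx_n$, where $L>0$. Let $u_\infty=\lim u_{0,R_j}$ along a sequence $R_j\to\infty$. Then $\nabla u_\infty(0)=0$ and $\partial_eu_\infty=Lx_n$. Therefore $\partial_nu_\infty(-e)=-L\neq0$.

Suppose that $Z$ contains a ball $B$, with $u=c$ on $B$. Then $u\le c$ on the half-cylinder $B-[0,\infty)e$. By the strong maximum principle, $u=c$ there. Rescaling gives $\nabla u_\infty(-e)=0$, a contradiction. Hence $\Omega=\mathbb R^n_+$.

Now let $v$ be any tangential derivative, say $v\ge0$, and put $L'=\sup v/x_n$. Lemma 2.3(i) now holds in the whole half-space, so Lemma 6.1 also applies to $L'x_n-v$. The rescalings of this function tend to $0$, so it vanishes identically. Thus $u=x_n\,a\cdot x'+f(x_n)$ for some $a\in\mathbb R^{n-1}$. The equation $F(D^2u)=1$ forces $f''$ to be constant. ∎

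For the remaining parts we need a boundary form of nondegeneracy. If $u>0$ at some point, then on the vertical segment below it there is a point $y$ with $u(y)>0$ and $\nabla u(y)\neq0$. Apply Lemma 2.1 in $V=B_r(y)\cap\mathbb R^n_+$. The maximum is positive, so it is not attained on $\{x_n=0\}$. Hence, whenever $V$ lies in the domain,
$$\sup_{B_r(y)\cap\mathbb R^n_+}u\ge c_0r^2.\tag{16}$$

**Proof of (b).** The hypothesis implies that $\nabla u(0)=0$ and that $u$ does not vanish identically near $0$. Since $\mathcal P^+(D^2u)\ge0$, Hopf's lemma shows that $u$ takes positive values arbitrarily near $0$. By (16), $\sup_{B_r^+}u\ge c_0r^2$ for all $r<1$.

Let $u_k$ satisfy the hypothesis, let $r_k\to0$, and let $p$ be a limit of $(u_k)_{0,r_k}$. Then $\nabla p(0)=0$ and $\sup_{B_r^+}p\ge c_0r^2$ for all $r$. If $p$ depends only on $x_n$, it is convex, and these properties force $p=\frac12\gamma(e_n)x_n^2$. So in every case, by (a),
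$$p=x_n(a\cdot x'+bx_n)\not\equiv0.\tag{17}$$
This function has no critical point in $\mathbb R^n_+$.

If (b) failed, there would be such solutions $u_k$ and points $x^k\in Z(u_k)$ with $r_k=|x^k|\to0$ and $x^k_n\ge\tau r_k$ for a fixed $\tau>0$. The limit $p$ would then have a critical point in $\mathbb R^n_+$, a contradiction. ∎

**Proof of (c).** Put $Z_0=\{u=|\nabla u|=0\}\cap B_1^+$ and $\Gamma_0=\partial Z_0\cap B_1^+$. Note that $\Gamma_0\subset\partial Z$.

Consider solutions $u_k$ and points $(y_k',t_k)\in\Gamma_0(u_k)$ with $|y_k'|\le\frac12$ and $t_k\to0$. Set
$$U_k(x)=t_k^{-2}u_k\big((y_k',0)+t_kx\big).$$
Any limit $U$ satisfies $U(e_n)=0$ and $e_n\in\partial Z(U)$. A polynomial $x_n(a\cdot x'+bx_n+c)$ with a critical point at $e_n$ has $a=0$. So by (a), $U$ depends only on $x_n$. As a function of $x_n$ it is convex, with $U(0)=U(1)=U'(1)=0$. Therefore
$$U=\tfrac12\gamma(e_n)(x_n-1)_+^2 .$$

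Fix $s\le\frac12$. For large $k$, Lemma 4.1 shows that $U_k$ is $\mathcal C(e_n,s)$-monotone in $B_{1/2}(e_n)$, and Proposition 4.4 applies at $e_n$. By Lemma 4.2, $U_k=0$ on $(e_n-\mathcal C(e_n,s))\cap B_{1/2}(e_n)$.

Moreover $U_k\to0$ uniformly on $B_{7/8}^+$, so (16) gives $U_k\le0$ in $B_{3/4}^+$ for large $k$. Since $U_k(\frac58e_n)=0$, the strong maximum principle gives $U_k=0$ in $B_{3/4}^+$.

The sequences were arbitrary. Hence there is a universal $t_0>0$ such that every $y\in\Gamma_0$ with $|y'|\le\frac12$ and $y_n\le t_0$ has the following two properties.

1. The open vertical segment below $y$ lies in $\operatorname{int}Z_0$.
2. In $B_{cy_n}(y)$, the set $Z_0$ is a $C^1$ subgraph in the direction $e_n$ with slope at most $\omega(y_n)$. After rescaling by $y_n$, the gradient of the graph function has a universal modulus of continuity.

By (b), choose a universal $r_0\le t_0$ such that, in the cylinder of size $r_0$, the set $Z$ lies in $\{x_n\le|x|/4\}$. Let $g(x')$ be the greatest height of a point of $Z_0$ above $x'$ in this cylinder, with $g(x')=0$ if there is none. Then $g(0)=0$ and $g\le r_0/2$.

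By property 1, $Z_0=\{0<x_n\le g(x')\}$ in the cylinder, and $\Gamma_0$ is the graph of $g$ over $\{g>0\}$. By property 2, the set $\{g>0\}$ is open, and on it $g$ is $C^1$ with $|\nabla g|\le\omega(g)$.

Since $Z_0$ is relatively closed, $g$ is also continuous at its zeros. The bound $|\nabla g|\le\omega(g)$ then shows that $g$ is $C^1$, with $\nabla g=0$ on $\{g=0\}$. For any $\tau>0$, we have $|\nabla g|\le\omega(\tau)$ on $\{g\le\tau\}$, and property 2 controls the oscillation of $\nabla g$ on $\{g\ge\tau/2\}$. This gives a universal modulus of continuity for $\nabla g$. ∎

**Proof of (d).** It suffices to show that $a=0$ for every limit $p$ in (17). Let $u_k$ now denote the rescalings that converge to $p$. Choose $z^k\in Z(u_k)$ with $z^k\to0$. Let $y^k$ maximize
$$\sqrt{x_n}-|x-z^k|$$
over the closure of $Z(u_k)\cap B_7^+$, and put $\delta_k=y^k_n>0$. Since $p$ has no critical point in $\mathbb R^n_+$, we have $\delta_k\to0$. Hence $y^k\to0$.

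Let $\bar y^k$ be the projection of $y^k$ onto $\{x_n=0\}$. For $\delta_k\le r\le1$, maximality gives
$$Z(u_k)\cap B_r^+(\bar y^k)\subset\{x_n\le2\delta_k+8r^2\}.$$
By (3), the hypothesis of Lemma 3.1(a) holds for the half-balls centred at $\bar y^k$. As in Proposition 3.2, we obtain (7) with $A=D^2p$.

Consequently, a subsequence of $(u_k)_{\bar y^k,\delta_k}$ converges to a solution $U$ in $\mathbb R^n_+$ that vanishes on $\{x_n=0\}$, with $\nabla U(e_n)=0$ and $U_{0,R}\to p$ as $R\to\infty$. As in the proof of (c), part (a) and $\nabla U(e_n)=0$ force $U$ to depend only on $x_n$. The same is then true of $p$, so $a=0$. ∎
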